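\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[subsection]{Hypothesis}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\scrA}{\mathscr{A}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\scrH}{\mathscr{H}}
\newcommand{\gothm}{\mathfrak{m}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\GL}{\mathrm{GL}}
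\newcommand{\rmM}{\mathrm{M}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gys}{\mathrm{Gys}}
\newcommand{\Res}{\mathrm{Res}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Completed cohomology of quaternionic Shimura varieties of different signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field, $p$ an odd prime, and $\bar\rho$ a two-dimensional modular mod $p$ Galois representation of $F$ with non-solvable image. We show that the $\bar\rho$-part of the integral cohomology of a tower of quaternionic Shimura varieties is the tensor product of a partial tensor induction and an adelic representation, and that the latter does not depend on the signature at infinity. In particular, the $p$-adic Banach and mod $p$ representations of $\GL_2(F\otimes\QQ_p)$ cut out by Hilbert modular varieties are those cut out by definite quaternion algebras or by Shimura curves. There is no condition on the decomposition of $p$ in $F$, nor on $\bar\rho$ at $p$.
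\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Completed cohomology is the main source of representations in the $p$-adic Langlands program. For modular curves, Emerton \cite{Em11} described it, under mild hypotheses, as the tensor product of a universal Galois representation and a representation of $\GL_2(\AAA^\infty)$ built from local correspondences. For a totally real field $F$ in which $p$ does not split completely, no such description is known. Instead, one \emph{defines} candidates for the local correspondence as Hecke eigenspaces in the completed cohomology attached to a quaternion algebra over $F$. Most work on these candidates, such as \cite{BDJ} and \cite{BHHMS}, deals with algebras split at no more than one real place.

Quaternion algebras with the same finite ramification have the same group of finite adelic points, but their Shimura varieties may have different dimensions. If $[F:\QQ]$ is even, for instance, then $\GL_2(\AAA_F^\infty)$ acts both on the tower of Hilbert modular varieties and on a tower of finite sets. The general conjectures on completed cohomology (see \cite{Em14} and \cite[\S9]{EGH}) lead one to expect that the signature at infinity affects only the Galois factor. The Jacquet--Langlands correspondence confirms this at finite level with $p$ inverted. However, it does not compare the integral lattices, and it is the lattice that determines the completion and the reduction modulo $p$. In this paper, we prove that the lattices agree.

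Several related results are known. For Shimura curves, the Galois representation can be factored out of the integral cohomology by the arguments of Boston--Lenstra--Ribet \cite{BLR} and Carayol \cite{Ca94}; see also \cite[\S5]{Sch}. In higher dimension, Nekov\'a\v r \cite{Nek} determined the Galois action with $p$ inverted, and Dimitrov \cite{Dim} studied the integral cohomology of Hilbert modular varieties in the Fontaine--Laffaille range, under a large image hypothesis on the tensor induction. The closest result to ours is due to Caraiani and Tamiozzo \cite{CT}. They proved the vanishing theorem recalled in Theorem~\ref{T:vanishing}. When $p$ splits completely in $F$, they also related the completed homology of Hilbert modular varieties to the local correspondence for $\GL_2(\QQ_p)$, under local hypotheses at $p$. Our comparison makes no use of a local correspondence.

\medskip
To state the result, let $p$ be an odd prime, and let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_p$, with residue field $k$. Fix a quaternion algebra $\BB$ over the finite adeles $\AAA_F^\infty$, and put $G=\BB^\times$. A set $\Sigma$ of real places of $F$ is called a \emph{signature} if there is a quaternion algebra over $F$ with finite part $\BB$ whose split real places are exactly those in $\Sigma$. Each signature gives a tower of Shimura varieties $\Sh_\Sigma(K)$ of dimension $d=\#\Sigma$, indexed by the open compact subgroups $K\subset G$. Write $\Gamma_\Sigma$ for the absolute Galois group of its reflex field.

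Let $\bar\rho\colon\mathrm{Gal}(\overline\QQ/F)\to\GL_2(k)$ be a representation that is modular for $\BB$, and let $\gothm$ be the corresponding Hecke maximal ideal. We put
\[
H_\Sigma=\varinjlim_K H^d\big(\Sh_\Sigma(K)_{\overline\QQ},\cO\big)_\gothm .
\]
This module carries commuting actions of $G$, of $\Gamma_\Sigma$, and of a local Hecke algebra $\TT$ that is independent of $\Sigma$. Let $\rho$ be the modular deformation of $\bar\rho$ to $\TT$, and let $r_\Sigma(\rho)$ be its partial tensor induction, which is a representation of $\Gamma_\Sigma$ on a free $\TT$-module of rank $2^d$. (See Section~\ref{Sec:cohomology} for the definitions.)

\begin{theorem}\label{T:intro}
Suppose that the image of $\bar\rho$ is not solvable. Then there is a smooth $\TT[G]$-module $\Pi$, depending only on $\BB$ and $\bar\rho$, such that for every signature $\Sigma$ we have an isomorphism of $\TT[\Gamma_\Sigma\times G]$-modules
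\[
H_\Sigma\simeq r_\Sigma(\rho)\otimes_\TT\Pi .
\]
\end{theorem}

The module $\Pi$ is made explicit in Theorem~\ref{T:main}. It is a space of automorphic forms on a definite quaternion algebra if $d$ is even, and the multiplicity space of $\rho$ in the cohomology of a tower of Shimura curves if $d$ is odd. The corresponding statements for completed cohomology, for its Hecke eigenspaces, and for mod $p$ cohomology follow formally (Corollary~\ref{C:completed}). Note that $r_\Sigma(\bar\rho)$ is allowed to be reducible, as it is when $d\geq2$ and $\bar\rho$ comes from $\QQ$. We do not prove that the action of $G$ at $p$ depends only on the restriction of $\rho$ to the decomposition groups at $p$, and we do not compare algebras with different finite ramification.

The proof uses two kinds of auxiliary primes $q$. At a prime of the first kind, the special fiber of $\Sh_\Sigma$ contains a divisor $Y$ that is a $\PP^1$-bundle over the special fiber of $\Sh_{\Sigma'}$, where $\Sigma'$ is obtained by removing two places from $\Sigma$:
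\[
\Sh_{\Sigma',\overline\FF_q}\longleftarrow Y\longrightarrow\Sh_{\Sigma,\overline\FF_q}.
\]
These divisors were described by Tian and Xiao \cite{TX16}, following ideas of Ribet \cite{Rib} and Helm \cite{Helm}. As in \cite{TX19} and \cite{HTX}, we study the Gysin map by composing it with restriction. The resulting intersection number is a $p$-adic unit, so the cohomology for $\Sigma'$ is a direct summand of that for $\Sigma$. Integral Gysin maps of this type also appear in the work of Liu and Tian \cite{LT} on level raising, and such correspondences are studied for general groups in \cite{XZ} and \cite{vHS}.

This summand has only a quarter of the total rank. To control the rest, we show that the cohomology for $\Sigma$ is a sum of $2^d$ isomorphic Hecke modules. A tensor structure of this sort is predicted by the plectic conjecture of Nekov\'a\v r and Scholl \cite{NS}. We obtain it from primes of the second kind, which are Taylor--Wiles primes \cite{TW}. If the level is raised at just one place above a completely split prime $q$, then the inertia at $q$ acts on just one tensor factor. Dividing this action by a generator of the augmentation ideal of the diamond operators gives an integral projector on that factor. The Krull--Schmidt theorem then finishes the proof.

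\medskip
Section~\ref{Sec:cohomology} fixes the notation, collects the known results that we need, and states the precise form of Theorem~\ref{T:intro}. The change of signature is treated in Section~\ref{Sec:divisors}, and the tensor structure in Section~\ref{Sec:TW}. In Section~\ref{Sec:proof}, we prove the main theorem and derive some consequences. Appendix~\ref{A:lattices} contains two elementary lemmas on lattices.

\section{Cohomology of quaternionic Shimura varieties}\label{Sec:cohomology}

\subsection{Notation}
We regard $F$ as a subfield of $\overline\QQ\subset\CC$. Let $\tilde F$ be its Galois closure, and $\Sigma_\infty$ the set of its embeddings into $\overline\QQ$, identified with the set of real places. For a number field $L$, we write $\Gamma_L=\mathrm{Gal}(\overline\QQ/L)$. Throughout, $p$ is an odd prime, and $\cO\subset\Qpb$ is the ring of integers of a finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $k$.

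Let $\BB$ be a quaternion algebra over $\AAA_F^\infty$, ramified at a finite set $S$ of finite places, which may include places above $p$. Put $G=\BB^\times$. By a \emph{level} we mean an open compact subgroup $K=\prod_vK_v$ of $G$, and we write $\scrH_K=\cO[K\backslash G/K]$. A finite place $v$ is \emph{good} for $K$ if $v\nmid p$, $v\notin S$, and $K_v$ is maximal. In this case we identify $K_v$ with $\GL_2(\cO_{F_v})$, and we have the usual Hecke operators $T_v,S_v\in\scrH_K$. A rational prime is \emph{good} for $K$ if it is odd and unramified in $F$, and all the places above it are good.

\subsection{Shimura varieties}
A \emph{signature} is a subset $\Sigma\subseteq\Sigma_\infty$ such that $\#(\Sigma_\infty\setminus\Sigma)\equiv\#S\pmod 2$. We always write $d=\#\Sigma$. Let $B_\Sigma$ be the quaternion algebra over $F$ ramified exactly at $S\cup(\Sigma_\infty\setminus\Sigma)$, and fix an isomorphism $B_\Sigma\otimes_F\AAA_F^\infty\simeq\BB$. The associated Shimura variety has complex points
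\[
\Sh_\Sigma(K)(\CC)=B_\Sigma^\times\big\backslash\big((\CC\setminus\RR)^\Sigma\times G/K\big).
\]
It has a canonical model over the fixed field of the stabilizer $\Gamma_\Sigma\subseteq\Gamma_\QQ$ of $\Sigma$. Note that $\Gamma_\Sigma\supseteq\Gamma_{\tilde F}$. For $\Sigma=\emptyset$, it is a finite set with trivial Galois action. Cohomology will always mean \'etale cohomology over an algebraic closure of the base field.

We call $K$ \emph{small} if $(B_\Sigma^\times\cap gKg^{-1})/(F^\times\cap K)$ is torsion free for every signature $\Sigma$ and every $g\in G$. Small levels are cofinal. If $K$ is small and $K'$ is a normal open subgroup of $K$, then $\Sh_\Sigma(K')\to\Sh_\Sigma(K)$ is an \'etale Galois cover with group $K/K'(F^\times\cap K)$.

\subsection{Partial tensor induction}
For each $\tau\in\Sigma_\infty$, choose $s_\tau\in\Gamma_\QQ$ extending $\tau$. Let $\rho\colon\Gamma_F\to\GL_2(R)$ be a representation over a commutative ring $R$. We define the representation $r_\Sigma(\rho)$ of $\Gamma_\Sigma$ on $\bigotimes_{\tau\in\Sigma}R^2$ by
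\[
\gamma\cdot\bigotimes_\tau x_\tau=\bigotimes_\tau y_\tau,\qquad\text{where }y_{\gamma\tau}=\rho(s_{\gamma\tau}^{-1}\gamma s_\tau)\,x_\tau .
\]
In particular,
\begin{equation}\label{E:tensor}
r_\Sigma(\rho)(\gamma)=\bigotimes_{\tau\in\Sigma}\rho(s_\tau^{-1}\gamma s_\tau)\qquad\text{for }\gamma\in\Gamma_{\tilde F}.
\end{equation}

\subsection{Automorphic representations}
Consider the cuspidal automorphic representations of $\GL_2(\AAA_F)$ that are cohomological for trivial coefficients (so of parallel weight two) and are discrete series at the places in $S$. The finite part of such a representation transfers to an irreducible smooth representation $\pi$ of $G$, which we view over $\Qpb$ by a fixed isomorphism $\CC\simeq\Qpb$. Let $\rho_\pi\colon\Gamma_F\to\GL_2(\Qpb)$ be the associated Galois representation. It is totally odd and compatible with the local Langlands correspondence away from $p$ \cite{Ca86,Ta89}. If $\pi^K\neq0$ and $v$ is good for $K$, then $\rho_\pi(\Frob_v)$ has characteristic polynomial
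\begin{equation}\label{E:hecke-poly}
X^2-T_vX+(Nv)S_v,
\end{equation}
evaluated on $\pi^K$.\footnote{We normalize Frobenius elements and canonical models so that no twist appears in Theorem~\ref{T:rational}. The other usual convention replaces $\rho_\pi$ there by a Tate twist of its dual, and has no effect on the arguments.}

Fix a continuous representation $\bar\rho\colon\Gamma_F\to\GL_2(k)$, and let $\scrA$ be the set of those $\pi$ for which $\rho_\pi$ reduces to $\bar\rho$. We assume the following for the rest of the paper.

\begin{hypothesis}\label{H:rho}
The set $\scrA$ is non-empty, the image of $\bar\rho$ is not solvable, and $k$ contains the eigenvalues of all the elements of this image.
\end{hypothesis}

Let $\gothm$ denote the maximal ideal attached to $\bar\rho$ in the polynomial algebra over $\cO$ on the $T_v$ and $S_v$, for $v$ outside a sufficiently large finite set. We shall use two results on the localized cohomology.

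\begin{theorem}[Caraiani--Tamiozzo {\cite[Theorems 7.1.1 and 7.5.2]{CT}}]\label{T:vanishing}
For every signature $\Sigma$ and every small level $K$, we have $H^i(\Sh_\Sigma(K),k)_\gothm=0$ for $i\neq d$.
\end{theorem}

(This is elementary for $d\leq1$.) Consequently, $H^i(\Sh_\Sigma(K),\cO)_\gothm$ vanishes for $i\neq d$. For $i=d$, it is a finite free $\cO$-module whose formation commutes with reduction modulo $\varpi^n$.

\begin{theorem}[{\cite{BL}, \cite{Rei}, \cite[Theorem 5.20]{Nek}}]\label{T:rational}
For every signature $\Sigma$ and every small level $K$, there is an isomorphism of $\scrH_K[\Gamma_\Sigma]$-modules
\[
H^d(\Sh_\Sigma(K),\cO)_\gothm\otimes_\cO\Qpb\simeq\bigoplus_{\pi\in\scrA}\pi^K\otimes r_\Sigma(\rho_\pi).
\]
\end{theorem}

In particular, the localization does not depend on the finite set of places omitted. We put $H_\Sigma=\varinjlim_KH^d(\Sh_\Sigma(K),\cO)_\gothm$.

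\begin{lemma}\label{L:descent}
Let $K$ be a small level.
\begin{enumerate}
\item We have $H_\Sigma^K=H^d(\Sh_\Sigma(K),\cO)_\gothm$.
\item Let $K'\subset K$ be a normal open subgroup that contains $F^\times\cap K$, and suppose that $K/K'$ is a $p$-group. Then $H_\Sigma^{K'}$ is free over $\cO[K/K']$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K'$ be a normal open subgroup of $K$, and put $\Delta=K/K'(F^\times\cap K)$ and $M=H^d(\Sh_\Sigma(K'),\cO)_\gothm$. By Theorem~\ref{T:vanishing}, the localized Hochschild--Serre spectral sequence has only one row. Hence
\[
H^i(\Delta,M)=H^{d+i}(\Sh_\Sigma(K),\cO)_\gothm\qquad\text{for all }i\geq 0.
\]
The case $i=0$ gives (1). For $i>0$ these groups vanish, so $H^1(\Delta,M/\varpi M)=0$. If $\Delta$ is a $p$-group, this forces $M/\varpi M$ to be free over $k[\Delta]$. Since $M$ is $\cO$-free, (2) follows.
\end{proof}

\subsection{The Hecke algebra}\label{S:hecke}
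From now on, all levels $K$ are small and satisfy $\pi^K\neq0$ for some $\pi\in\scrA$. Let $\TT_K$ be the $\cO$-subalgebra of $\prod_{\pi\in\scrA,\,\pi^K\neq0}\Qpb$ generated by the elements $(\tr\rho_\pi(\gamma))_\pi$ for $\gamma\in\Gamma_F$. It is a finite local $\cO$-algebra with residue field $k$. By the Chebotarev density theorem, it is generated by the $T_v$ and $S_v$ for the good places $v$ outside any given finite set. Thus it acts on $H_\Sigma^K$ for every $\Sigma$, and we have the following.
\begin{equation}\label{E:omit}
\parbox{0.8\textwidth}{If $q$ is good for $K$, then $\scrH_K$ and its prime-to-$q$ part have the same image in $\End\big(\bigoplus_\Sigma H_\Sigma^K\big)$.}
\end{equation}

By \cite{Ca94}, there is a representation $\Gamma_F\to\GL_2(\TT_K)$, unique up to conjugation, that specializes to each $\rho_\pi$. For $K'\subset K$, the map $\GL_2(\TT_{K'})\to\GL_2(\TT_K)$ is surjective. So these representations can be chosen compatibly along a cofinal sequence of levels, and we obtain
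\[
\rho\colon\Gamma_F\longrightarrow\GL_2(\TT),\qquad\TT:=\varprojlim_K\TT_K .
\]
We write $\gothm$ also for the maximal ideal of $\TT$.

Fix a signature $\Sigma_0$ with $\#\Sigma_0\leq1$, and put
\[
\Pi=\Hom_{\TT[\Gamma_{\Sigma_0}]}\big(r_{\Sigma_0}(\rho),H_{\Sigma_0}\big).
\]
When $\Sigma_0=\emptyset$, this is simply the $\gothm$-part of the space of locally constant $\cO$-valued functions on $B_\emptyset^\times\backslash G$.

\begin{theorem}\label{T:main}
Under Hypothesis~\ref{H:rho}, for every signature $\Sigma$ there is an isomorphism of $\TT[\Gamma_\Sigma\times G]$-modules $H_\Sigma\simeq r_\Sigma(\rho)\otimes_\TT\Pi$.
\end{theorem}

We prove this in Subsection~\ref{S:proof}, after the preparations of the next two sections.

\section{Goren--Oort divisors and change of signature}\label{Sec:divisors}

\subsection{Special fibers}
Let $\Sigma$ be a signature, let $\tau\neq\tau'$ be two of its elements, and put $\Sigma'=\Sigma\setminus\{\tau,\tau'\}$. Let $q$ be a prime that is good for a level $K$. We write $K=K^qK_q$, and denote by $G^q$ the prime-to-$q$ part of $G$. An embedding $\overline\QQ\hookrightarrow\overline\QQ_q$ identifies $\Sigma_\infty$ with the set of embeddings of $F$ into $\QQ_q^{\mathrm{ur}}$, on which the arithmetic Frobenius $\sigma$ acts.

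For sufficiently small open compact subgroups $U\subset G^q$, the varieties $\Sh_\Sigma(UK_q)$ and $\Sh_{\Sigma'}(UK_q)$ have smooth integral models at $q$, compatibly with the action of $G^q$ \cite{TX16}. Denote their geometric special fibers by $X_U$ and $X'_U$. The cohomology of these special fibers with coefficients in $\cO$ is $G^q$-equivariantly isomorphic to that of the generic fibers. This is smooth and proper base change, except for Hilbert modular varieties, for which see \cite{LS}.

\begin{theorem}[Tian--Xiao {\cite[Theorem 5.2 and \S6]{TX16}}]\label{T:GO}
Suppose that $\sigma\tau'=\tau$. Then the vanishing locus of the partial Hasse invariant at $\tau$ is a smooth divisor $i\colon Y_U\hookrightarrow X_U$, and there is a $\PP^1$-bundle morphism $f\colon Y_U\to X'_U$. Both maps are $G^q$-equivariant as $U$ varies. The normal bundle of $Y_U$ in $X_U$ has degree $-2q$ on every fiber of $f$.
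\end{theorem}

\begin{proposition}\label{P:summand}
For every level $K$, the $\scrH_K$-module $H_{\Sigma'}^K$ is isomorphic to a direct summand of $H_\Sigma^K$.
\end{proposition}

\begin{proof}
The group $\mathrm{Gal}(\tilde F/\QQ)$ acts transitively on $\Sigma_\infty$. By the Chebotarev density theorem, we can therefore choose a prime $q$ good for $K$ and an embedding $\overline\QQ\hookrightarrow\overline\QQ_q$ such that $\sigma\tau'=\tau$. Trivialize $\ZZ_p(1)$ over $\overline\FF_q$, and consider the maps
\[
H^{d-2}(X'_U,\cO)\xrightarrow{\ \Gys\,=\,i_*f^*\ }H^d(X_U,\cO)\xrightarrow{\ \Res\,=\,f_*i^*\ }H^{d-2}(X'_U,\cO).
\]
The push-forwards are defined because $i$ and $f$ are proper morphisms of smooth varieties. If $\mathcal N$ is the normal bundle of $Y_U$, the self-intersection formula and the projection formula give
\[
\Res\circ\Gys(x)=f_*\big(c_1(\mathcal N)\cup f^*x\big)=-2q\,x .
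\]
Since $p\nmid2q$, the composite is an automorphism.

Both maps commute with the transition maps of the towers and with $G^q$. Now localize at $\gothm$, pass to the limit over $U$, and take $K^q$-invariants. By Lemma~\ref{L:descent}(1), we obtain maps
\[
H_{\Sigma'}^K\longrightarrow H_\Sigma^K\longrightarrow H_{\Sigma'}^K
\]
with composite $-2q$. They commute with the prime-to-$q$ part of $\scrH_K$, and hence with all of $\scrH_K$ by \eqref{E:omit}.
\end{proof}

\section{Taylor--Wiles primes and the Galois action}\label{Sec:TW}

In this section we fix a signature $\Sigma$ and a level $K$, and we put $M=H_\Sigma^K$. Our aim is the following statement, whose proof occupies the whole section.

\begin{proposition}\label{P:tensor}
There is an $\scrH_K$-module $N$ that is a direct summand of $M$, together with an isomorphism of $\scrH_K[\Gamma_\Sigma]$-modules $M\simeq r_\Sigma(\rho)\otimes_\TT N$.
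\end{proposition}

We may assume that $\Sigma\neq\emptyset$. Write $r=r_\Sigma(\rho)$ and
\[
\scrE=\End_\TT(r)=\bigotimes_{\tau\in\Sigma}\rmM_2(\TT).
\]
For $a\in\rmM_2(\TT)$, let $a_\tau\in\scrE$ be the element that acts by $a$ on the factor $\tau$ and by the identity on the other factors. We will extend the action of $\Gamma_\Sigma$ on $M$ to an action of $\scrE$.

\begin{lemma}\label{L:image}
\begin{enumerate}
\item For every $n\geq1$, the group $\bar\rho(\Gamma_{\tilde F(\zeta_{p^n})})$ is not solvable. In particular, it contains an element with distinct eigenvalues.
\item Let $e\in\rmM_2(\TT)$ be an idempotent of rank one. Then the elements $r(\gamma)e_\tau r(\gamma)^{-1}$, for $\gamma\in\Gamma_{\tilde F}$ and $\tau\in\Sigma$, generate $\scrE$ as a $\TT$-algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Dickson's classification, the projective image of $\bar\rho$ is $A_5$, $\mathrm{PSL}_2(\FF_Q)$, or $\mathrm{PGL}_2(\FF_Q)$ with $Q\geq5$. Every non-trivial normal subgroup of such a group is non-solvable. As $\tilde F$ is totally real, the normal subgroup $\Gamma_{\tilde F}$ of $\Gamma_F$ contains a complex conjugation. Its image is not scalar, because $\bar\rho$ is odd and $p\neq2$. So $\bar\rho(\Gamma_{\tilde F})$ is not solvable, and this persists over abelian extensions of $\tilde F$. Finally, if no element of a subgroup of $\GL_2(k)$ has distinct eigenvalues, then its projective image is a $p$-group, and the subgroup is solvable.

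(2) By \eqref{E:tensor} and the normality of $\Gamma_{\tilde F}$ in $\Gamma_\QQ$, it suffices to show that the conjugates of $e$ under $\rho(\Gamma_{\tilde F})$ generate $\rmM_2(\TT)$. By Nakayama's lemma, we may work over $k$. A subalgebra of $\rmM_2(k)$ containing an idempotent of rank one is, in a suitable basis, the algebra of diagonal matrices, of upper triangular matrices, or of all matrices. Ours is normalized by $\bar\rho(\Gamma_{\tilde F})$. The first two have solvable normalizers, so they are excluded by (1).
\end{proof}

\subsection{Auxiliary levels}
Fix $n\geq1$. By Lemma~\ref{L:image}(1) and the Chebotarev density theorem, there is a place $v$ of $F$, lying above a prime $q$, such that
\begin{itemize}
\item $q$ is good for $K$, splits completely in $F$, and satisfies $q\equiv1\pmod{p^n}$;
\item $\bar\rho(\Frob_v)$ has two distinct eigenvalues $\alpha,\beta\in k$.
\end{itemize}
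Let $\Delta$ be the quotient of order $p^n$ of $(\cO_F/v)^\times$. Let $K_0\subset K$ be the subgroup of elements whose $v$-component $\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)$ satisfies $c\equiv0\pmod v$, and let $K_1$ be the kernel of the homomorphism $K_0\to\Delta$ given by $a/a'$. We stress that the level is unchanged at the other places above $q$. The operator
\[
U_v=\sum_{b\bmod q}\begin{pmatrix}q&b\\0&1\end{pmatrix}_{\!v}
\]
acts on $H_\Sigma^{K_0}$ and $H_\Sigma^{K_1}$. It commutes with $\Delta$, with $\Gamma_\Sigma$, and with the prime-to-$q$ part $\scrH_K^q$ of $\scrH_K$. For $j=0,1$, let $M_j$ be the direct summand of $H_\Sigma^{K_j}$ on which the eigenvalues of $U_v$ reduce to $\alpha$.

Choose a place $w$ of $\overline\QQ$ above $v$, with decomposition group $D_w$ and inertia group $I_w$ in $\Gamma_\QQ$. Both are contained in $\Gamma_{\tilde F}$. Fix a Frobenius element $\phi\in D_w$. By Hensel's lemma, the characteristic polynomial of $\rho(\phi)$ has a root in $\TT$ lifting $\alpha$; let $e\in\rmM_2(\TT)$ be the corresponding eigenprojector. Fix also $\iota\in I_w$ whose image $t\in\Delta$ under local class field theory is a generator.

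The next lemma is standard in the Taylor--Wiles method; see \cite{TW} and \cite[\S2]{Ta06}. We include the proof, since it is usually stated only for $d\leq1$.

\begin{lemma}\label{L:TW}
\begin{enumerate}
\item We have $M_1\otimes_\cO\Qpb\simeq\bigoplus_{\pi}W_\pi\otimes r_\Sigma(\rho_\pi)$, where $\pi$ runs through the elements of $\scrA$ with $\pi^{K_1}\neq0$, and $W_\pi$ is a subspace of $\pi^{K_1}$ on which $\Delta$ acts by a character $\chi_\pi$. Moreover, if we identify $\rho_\pi$ with the specialization of $\rho$ at $\pi$, then
\[
\rho_\pi(\iota)=\chi_\pi(t)\,e+\chi_\pi(t)^{-1}(1-e).
\]
\item The module $M_1$ is free over $\cO[\Delta]$, and there is an isomorphism $M_1/(t-1)M_1\simeq M$ that commutes with $\TT$, $\Gamma_\Sigma$ and $\scrH_K^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $q\equiv1\pmod p$ and $\alpha\neq\beta$, every lift of $\bar\rho|_{D_w}$ is a direct sum of two characters. By local-global compatibility, $\pi_v$ is then the normalized induction of a pair of characters $(\mu_1,\mu_2)$, for every $\pi\in\scrA$. We order them so that $q^{1/2}\mu_1(q)$ reduces to $\alpha$ and $q^{1/2}\mu_2(q)$ reduces to $\beta$.

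Suppose that $\pi^{K_1}\neq0$. Then the restriction of $\mu_1$ to $\cO_{F_v}^\times$ is a character $\chi_\pi$ of $\Delta$, and that of $\mu_2$ is $\chi_\pi^{-1}$. The $K_{1,v}$-invariants of $\pi_v$ form the sum of two lines. On the $j$-th line, $U_v$ acts by $q^{1/2}\mu_j(q)$ and $\Delta$ acts by $\mu_j$. Only the first line contributes to $M_1$, so the decomposition follows from Theorem~\ref{T:rational}. The idempotent $e$ projects onto the character of $D_w$ that corresponds to $\mu_1$, which gives the formula for $\rho_\pi(\iota)$.

(2) The group $K_1$ contains $F^\times\cap K$. Hence $H_\Sigma^{K_1}$ is free over the local ring $\cO[\Delta]$ by Lemma~\ref{L:descent}(2), and so is its direct summand $M_1$. The norm element of $\Delta$ therefore induces an isomorphism $M_1/(t-1)M_1\simeq M_1^\Delta=M_0$.

It remains to identify $M_0$ with $M$. By the proof of (1), every $\pi\in\scrA$ with $\pi^{K_0}\neq0$ is unramified at $v$, and $M_0$ has the same rank as $M$. Let $A,B\in\TT_K$ be the roots of \eqref{E:hecke-poly} that lift $\alpha,\beta$. Then $(U_v-A)(U_v-B)=0$ on $H_\Sigma^{K_0}$, so $U_v-B$ maps $M$ into $M_0$. Let $\Tr\colon H_\Sigma^{K_0}\to M$ be the trace. For $m\in M$ we have $U_vm=T_vm-\left(\begin{smallmatrix}1&0\\0&q\end{smallmatrix}\right)m$, whence $\Tr(U_vm)=qT_vm$. Thus
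\[
\Tr\big((U_v-B)m\big)=\big(q(A+B)-(q+1)B\big)m=(qA-B)m .
\]
Since $qA-B$ reduces to $\alpha-\beta\neq0$, the map $U_v-B\colon M\to M_0$ is a split injection. As the ranks agree, it is an isomorphism.
\end{proof}

\begin{lemma}\label{L:inertia}
For $\tau\in\Sigma$, put $\iota^\tau=s_\tau\iota s_\tau^{-1}\in\Gamma_{\tilde F}$. Then $\iota^\tau$ acts trivially on $M$. For every $\pi\in\scrA$ with $\pi^{K_1}\neq0$, it acts on $r_\Sigma(\rho_\pi)$ by
\[
\chi_\pi(t)\,e_\tau+\chi_\pi(t)^{-1}(1-e_\tau).
\]
\end{lemma}

\begin{proof}
By \eqref{E:tensor}, $\iota^\tau$ acts on the factor $\tau'$ of $r_\Sigma(\rho_\pi)$ by $\rho_\pi(s\iota s^{-1})$, where $s=s_{\tau'}^{-1}s_\tau$. The element $s\iota s^{-1}$ belongs to the inertia group of the place $sw$. This place lies above $v$ if and only if $s\in\Gamma_FD_w=\Gamma_F$, that is, if and only if $\tau'=\tau$. Since $\rho_\pi$ is unramified at the other places above $q$, the action on the factors $\tau'\neq\tau$ is trivial. The formula now follows from Lemma~\ref{L:TW}(1). If $\pi^K\neq0$, then $\chi_\pi=1$. As $M$ is torsion free, Theorem~\ref{T:rational} shows that $\iota^\tau$ acts trivially on it.
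\end{proof}

\begin{lemma}\label{L:mod-pn}
There is a homomorphism of $\TT$-algebras $\theta_n\colon\scrE\to\End_{\scrH_K}(M/p^nM)$ that sends $r(\gamma)$ to the action of $\gamma$, for every $\gamma\in\Gamma_\Sigma$.
\end{lemma}

\begin{proof}
Put $\nu=\sum_{\delta\in\Delta}\delta$ and $x=t-t^{-1}$. As $p$ is odd, $x$ is a unit multiple of $t-1$ in $\cO[\Delta]$. The ring $\cO[\Delta]/(\nu)$ is $\cO$-free, and its quotient by $x$ is $\cO/p^n\cO$. By Lemma~\ref{L:TW}(2), the module $M'=M_1/\nu M_1$ is therefore $\cO$-free, and
\begin{equation}\label{E:reduction}
M'/xM'\simeq M/p^nM .
\end{equation}
By Lemma~\ref{L:TW}(1), we may view $M'$ as a submodule of
\[
M'\otimes_\cO\Qpb\simeq\bigoplus_{\chi_\pi\neq1}W_\pi\otimes r_\Sigma(\rho_\pi).
\]
Let $\scrE$ act on this space through the second tensor factors. The action extends those of $\TT$ and $\Gamma_\Sigma$, and it commutes with $\Delta$ and $\scrH_K^q$. We claim that it preserves $M'$.

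Since $\chi_\pi\neq1$ and $\Delta$ has odd order, $x$ is invertible on $M'\otimes_\cO\Qpb$. By Lemma~\ref{L:inertia}, we have on this space
\[
e_\tau=x^{-1}(\iota^\tau-t^{-1})\qquad\text{for every }\tau\in\Sigma .
\]
Both $\iota^\tau$ and $t$ act trivially on $M'/xM'$, the former by \eqref{E:reduction} and Lemma~\ref{L:inertia}. Hence $(\iota^\tau-t^{-1})M'\subseteq xM'$, which means that $e_\tau$ preserves $M'$. As $\TT$ and $\Gamma_{\tilde F}$ also preserve $M'$, the claim follows from Lemma~\ref{L:image}(2).

Reducing modulo $x$, we obtain an action of $\scrE$ on $M/p^nM$. It extends the actions of $\TT$ and $\Gamma_\Sigma$ and commutes with $\scrH_K^q$. By \eqref{E:omit}, it commutes with $\scrH_K$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:tensor}}
For each $n$, the set of homomorphisms $\theta_n$ as in the statement of Lemma~\ref{L:mod-pn} is finite and non-empty. These sets form a projective system under reduction, so their limit is non-empty. An element of the limit is a homomorphism of $\TT$-algebras $\theta\colon\scrE\to\End_{\scrH_K}(M)$ that sends $r(\gamma)$ to the action of $\gamma$.

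Choose a $\TT$-basis of $r$, let $\epsilon\in\scrE$ be the projector onto the first basis vector, and put $N=\theta(\epsilon)M$. Then $\scrE\epsilon\simeq r$ as an $\scrE$-module. By Morita equivalence, the natural map $\scrE\epsilon\otimes_\TT N\to M$ is an isomorphism. It commutes with $\scrH_K$ and $\scrE$, and hence with $\Gamma_\Sigma$. \hfill$\Box$

\section{Comparison of the signatures}\label{Sec:proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{S:proof}
We first work at a fixed level $K$. For each signature $\Sigma$, Proposition~\ref{P:tensor} gives an $\scrH_K$-module $N_\Sigma$ with
\[
H_\Sigma^K\simeq r_\Sigma(\rho)\otimes_\TT N_\Sigma .
\]
In particular, $H_\Sigma^K\simeq N_\Sigma^{\oplus2^d}$ as an $\scrH_K$-module. By Theorem~\ref{T:rational}, we have $N_\Sigma\otimes_\cO\Qpb\simeq\bigoplus_{\pi\in\scrA}\pi^K$. The non-zero terms of this sum are simple and pairwise non-isomorphic, and the sum does not depend on $\Sigma$.

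Suppose that $\Sigma'$ is obtained from $\Sigma$ by removing two places. Then $N_{\Sigma'}$ is a direct summand of $H_{\Sigma'}^K$, and hence of $N_\Sigma^{\oplus2^d}$ by Proposition~\ref{P:summand}. Lemma~\ref{L:KS} gives $N_{\Sigma'}\simeq N_\Sigma$.

Any two signatures are connected by a sequence of removals and additions of two places, with one exception: $F$ is quadratic, and the signatures are $\{\tau\}$ and $\{\tau'\}$. In that case, the two towers of Shimura curves, with their $G$-actions, are the base changes along $\tau$ and $\tau'$ of a single tower over $F$ (see \cite{DN} and \cite[\S3.1]{YZZ}). Thus $N_{\{\tau\}}^{\oplus2}\simeq N_{\{\tau'\}}^{\oplus2}$, and Lemma~\ref{L:KS} applies again. We conclude that $N_\Sigma\simeq N_{\Sigma_0}$ for every $\Sigma$.

Since $r_{\Sigma_0}(\bar\rho)$ is absolutely irreducible, the map $\TT[\Gamma_{\Sigma_0}]\to\End_\TT(r_{\Sigma_0}(\rho))$ is surjective. It follows that
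\[
\Pi^K\simeq\Hom_{\TT[\Gamma_{\Sigma_0}]}\big(r_{\Sigma_0}(\rho),\,r_{\Sigma_0}(\rho)\otimes_\TT N_{\Sigma_0}\big)=N_{\Sigma_0}.
\]
We have now shown that, for every level $K$, the $K$-invariants of $H_\Sigma$ and of $r_\Sigma(\rho)\otimes_\TT\Pi$ are isomorphic as $\scrH_K[\Gamma_\Sigma]$-modules. By Lemma~\ref{L:limit}, there is a $\Gamma_\Sigma\times G$-equivariant isomorphism $H_\Sigma\simeq r_\Sigma(\rho)\otimes_\TT\Pi$. It is $\TT$-linear, because each $\TT_K$ is generated by Hecke operators. \hfill$\Box$

\subsection{Completed cohomology}
For an open compact subgroup $K^p$ of the prime-to-$p$ part of $G$, put
\[
\tilde H_\Sigma(K^p)=\varprojlim_n\varinjlim_{K_p}H^d\big(\Sh_\Sigma(K^pK_p),\cO/\varpi^n\big)_\gothm .
\]
Let $\tilde\Pi(K^p)$ be the $\varpi$-adic completion of $\Pi^{K^p}$, and let $G_p$ be the $p$-component of $G$.

\begin{corollary}\label{C:completed}
Let $\Sigma$ be a signature.
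\begin{enumerate}
\item We have $\tilde H_\Sigma(K^p)\simeq r_\Sigma(\rho)\otimes_\TT\tilde\Pi(K^p)$ as $\TT[\Gamma_\Sigma\times G_p]$-modules.
\item Let $\lambda\colon\TT\to\cO$ be a continuous homomorphism of $\cO$-algebras, not necessarily classical, and let $\rho_\lambda$ be the corresponding specialization of $\rho$. Then the $\lambda$-eigenspaces satisfy
\[
\tilde H_\Sigma(K^p)[\lambda]\simeq r_\Sigma(\rho_\lambda)\otimes_\cO\tilde\Pi(K^p)[\lambda].
\]
\item As representations of $\Gamma_\Sigma\times G$, we have
\[
\Big(\varinjlim_KH^d(\Sh_\Sigma(K),k)_\gothm\Big)[\gothm]\simeq r_\Sigma(\bar\rho)\otimes_k(\Pi/\varpi\Pi)[\gothm].
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{T:vanishing} and Lemma~\ref{L:descent}(1), $\tilde H_\Sigma(K^p)$ is the $\varpi$-adic completion of $H_\Sigma^{K^p}$, and the limit in (3) is $H_\Sigma/\varpi H_\Sigma$. Since $r_\Sigma(\rho)$ is finite free over $\TT$, tensoring with it commutes with completion, with reduction modulo $\varpi$, and with taking the submodule killed by an ideal of $\TT$. So all three statements follow from Theorem~\ref{T:main}.
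\end{proof}

The group $\{\pm1\}^\Sigma$ of partial complex conjugations acts on $\Sh_\Sigma(K)(\CC)$ and commutes with $G$. As $p$ is odd, $H_\Sigma$ is the direct sum of its eigenspaces $H_\Sigma^\varepsilon$, where $\varepsilon$ runs through the characters of this group.

\begin{corollary}
For every signature $\Sigma$ and every $\varepsilon$, the $\cO[G]$-module $H_\Sigma^\varepsilon$ is isomorphic to $\Pi$.
\end{corollary}

\begin{proof}
By the Eichler--Shimura isomorphism, each $\pi\in\scrA$ occurs exactly once in $H_\Sigma^\varepsilon\otimes_\cO\Qpb$. By Theorem~\ref{T:main}, $H_\Sigma^\varepsilon$ is a direct summand of $\Pi^{\oplus2^d}$. Now apply Lemma~\ref{L:KS} at each level, and then Lemma~\ref{L:limit}.
\end{proof}

\begin{remark}
(1) Take $\BB=\rmM_2(\AAA_F^\infty)$ and $\Sigma=\Sigma_\infty$, so that $\Sh_\Sigma$ is the Hilbert modular tower. Then $(\Pi/\varpi\Pi)[\gothm]$ is the mod $p$ representation considered in \cite{BDJ} for the quaternion algebra $B_{\Sigma_0}$. Hence every statement on its structure applies also to the middle cohomology of Hilbert modular varieties.

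(2) The isomorphism in Theorem~\ref{T:main} is not canonical, since it is obtained from the Krull--Schmidt theorem and by compactness. The auxiliary primes vary with the level, and this is how we obtain equivariance under all of $G$.
\end{remark}

\appendix
\section{Two lemmas on lattices}\label{A:lattices}

\begin{lemma}\label{L:KS}
Let $\scrH$ be an $\cO$-algebra, and let $N$ and $N'$ be $\scrH$-modules that are finite free over $\cO$. Suppose that $N\otimes_\cO\Qpb$ is a direct sum of pairwise non-isomorphic simple modules, and that it is isomorphic to $N'\otimes_\cO\Qpb$. If $N'$ is a direct summand of $N^{\oplus m}$ for some $m$, then $N'\simeq N$.
\end{lemma}

\begin{proof}
The endomorphism ring of an $\scrH$-module that is finite over $\cO$ is a finite $\cO$-algebra. As $\cO$ is complete, this ring is local if the module is indecomposable. So the Krull--Schmidt theorem holds for such modules. Write $N=\bigoplus_iN_i$ with each $N_i$ indecomposable. Then $N'\simeq\bigoplus_iN_i^{\oplus m_i}$ for some integers $m_i\geq0$. A simple constituent of $N_i\otimes_\cO\Qpb$ occurs there once, and does not occur in $N_j\otimes_\cO\Qpb$ for $j\neq i$. Its multiplicity in $N'\otimes_\cO\Qpb$ is therefore $m_i$. Hence $m_i=1$ for all $i$.
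\end{proof}

\begin{lemma}\label{L:limit}
Let $\Gamma$ be a group, and let $H$ and $H'$ be $\cO[\Gamma\times G]$-modules that are smooth for $G$. Suppose that, for every sufficiently small level $K$, the modules $H^K$ and $H'^K$ are finite free over $\cO$ and isomorphic over $\scrH_K[\Gamma]$. Then $H\simeq H'$.
\end{lemma}

\begin{proof}
Choose a cofinal decreasing sequence of such levels $K(1)\supset K(2)\supset\cdots$, each normal in $K(1)$. The set $J_n$ of $\scrH_{K(n)}[\Gamma]$-linear isomorphisms $H^{K(n)}\to H'^{K(n)}$ is non-empty and compact for the $p$-adic topology. An element of $J_{n+1}$ commutes with $K(n)/K(n+1)$, so it restricts to an isomorphism on $K(n)$-invariants. This restriction belongs to $J_n$. Indeed, $\scrH_{K(n)}[1/p]$ is the subalgebra of $\scrH_{K(n+1)}[1/p]$ cut out by the idempotent of $K(n)$, and the modules are torsion free.

The restriction maps are continuous, so $\varprojlim J_n$ is non-empty. An element of this limit is a $\Gamma$-equivariant isomorphism $H\to H'$. After inverting $p$, it commutes with all locally constant functions of compact support on $G$, and hence with $G$.
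\end{proof}

\end{document}
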